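# An explicit Jordan constant for Cremona groups in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every finite group of birational transformations of an $n$-dimensional rationally connected complex variety has a normal abelian subgroup of index at most $8^{200^n}$, and that its Sylow $p$-subgroups are normal for $p>25^n$. The proof does not use boundedness of Fano varieties. It combines an extension of Haution's fixed point theorem with volume comparison. It therefore also applies to Calabi–Yau varieties with $\chi(\mathcal O)\neq0$, and shows that the birational groups of projective hyperkähler manifolds of a given dimension are uniformly Jordan.

## 1. Introduction

A group is *Jordan* if, for some constant $J$, each of its finite subgroups has a normal abelian subgroup of index at most $J$. Serre [Ser, 6.1] asked whether the Cremona group $\mathrm{Cr}_n(\mathbb C)=\mathrm{Bir}(\mathbb P^n)$ is Jordan.

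### Previous results

Prokhorov and Shramov [PS16], together with Birkar's theorem on boundedness of Fano varieties [Bir], proved that one constant $J(n)$ works for all rationally connected varieties of dimension $n$. This proof gives no value for $J(n)$.

The optimal constant for $\mathrm{Cr}_2(\mathbb C)$ is $7200$ [Yas]. In dimension three there is always an abelian subgroup of index at most $10368$ [PS17]. To my knowledge, no explicit bound was known for any $n\ge4$. Duncan, Heath and Urech [DHU] describe explicit bounds on the representation dimension of finite subgroups of $\mathrm{Cr}_n$ as out of reach, because such bounds would give explicit Jordan constants.

Explicit results were known for certain $p$-groups. Haution [Hau19] proved that a $p$-group acting on a projective variety $X$ has a fixed point if $\dim X<p-1$ and $p\nmid\chi(X,\mathcal O_X)$. J. Xu [XuJ] deduced that finite $p$-subgroups of $\mathrm{Cr}_n(\mathbb C)$ are abelian for $p>n+1$. Kollár and Zhuang [KZ] found small orbits for abelian $p$-groups in any dimension; see also [Hau26]. These results treat one prime at a time. They do not exclude $\mathrm{PSL}_2(\mathbb F_p)$, whose Sylow subgroups are cyclic or dihedral.

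### New results

**Theorem A.** Let $X$ be a smooth complex projective variety of dimension $n\ge1$. Assume one of the following:

- **(RC)** $X$ is rationally connected.
- **(CY)** $\chi(X,\mathcal O_X)\ne0$, and $X$ is birational to a projective variety with canonical singularities and torsion canonical class.

Let $G\subset\mathrm{Bir}(X)$ be a finite group. Then:

1. For every prime $p>25^n$, the group $G$ has a normal abelian Sylow $p$-subgroup.
2. $G$ has a characteristic abelian subgroup $A$, generated by at most $n$ elements, with
$$[G:A]\ \le\ 2^{\,72n^5+20n^3w}\ \le\ 8^{200^n}.$$
Here $w$ is the number of primes $p\le25^n$ dividing $|G|$.

A finite group of birational maps is defined over a finitely generated field. So the theorem applies to $\mathrm{Cr}_n(k)$ for every field $k$ of characteristic zero.

Case (CY) includes all projective hyperkähler manifolds and all even-dimensional strict Calabi–Yau manifolds. For hyperkähler manifolds it answers affirmatively the question of Kurnosov and Yasinsky [KY] whether the Jordan constant can be bounded in terms of the dimension alone.

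**Corollary B.**

1. If a Sylow $p$-subgroup of a finite group $G$ is not normal, then every rationally connected variety with a faithful $G$-action has dimension at least $\log_{25}p$. The same bound holds for the essential dimension of $G$ over $\mathbb C$. In particular, $\mathrm{ed}_{\mathbb C}\,\mathrm{PSL}_2(\mathbb F_p)\ge\log_{25}p$.
2. Every finite subgroup of $\mathrm{Cr}_n(\mathbb C)$ has a faithful complex representation of dimension at most $n\cdot8^{200^n}$.
3. The conclusions of Theorem A hold for every finite group acting faithfully, with a fixed point, on a quasi-projective klt variety of dimension $n$.

These are explicit forms of results that were obtained from Birkar's theorem in [Rei], [DHU] and [BFMS], respectively.

The first ingredient of the proof extends Haution's theorem for smooth varieties to all dimensions and all nonzero values of $\chi$. Write $v$ for the $p$-adic valuation.

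**Theorem C.** Let a finite $p$-group $G$ act faithfully on a smooth connected projective variety $X$ of dimension $n$, over an algebraically closed field of characteristic different from $p$. Suppose that $\chi=\chi(X,\mathcal O_X)\neq0$. Then $G$ has an abelian subgroup which fixes a point of $X$, is generated by at most $n$ elements, and has index at most
$$p^{(n+1)\left(v(\chi)+4\lfloor n/(p-1)\rfloor\right)}.$$

### Method and scope

A Fano or Calabi–Yau variety carries an invariant metric of nonnegative Ricci curvature. Theorem C supplies fixed points. If two $p$-elements do not commute, we choose such a pair whose fixed sets are as close as possible. For large $p$, a packing estimate then gives a contradiction.

This argument is modelled on the commutator arguments of Bieberbach and Frobenius and on Gromov's packing arguments. The induction on dimension uses ideas of Hacon–McKernan [HM] and Prokhorov–Shramov [PS16]. Ricci bounds have been applied to fundamental groups through the generalized Margulis lemma [KW, FGSW]. That lemma is proved by compactness, and we do not use it.

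For singular varieties, we take volume comparison from a theorem of Guo, Song and Sturm [GSS], stated in §5. It is the only input to the proofs that I cite from a preprint.

I do not expect the bound to be sharp. The action of $A_5\wr S_n$ on $(\mathbb P^1)^n$ gives the lower bound $60^n\,n!$. In Theorem A, the second exponential comes only from the number of primes $w$.

## 2. Conventions

Except in §3, varieties are complex and irreducible. We call a variety *rationally connected* if a smooth projective model of it is. A point is rationally connected. We freely use equivariant resolution, and the fact that a finite subgroup of $\mathrm{Bir}(X)$ acts biregularly on some smooth projective model of $X$.

Let $G$ be a finite group. A *$p$-element* is an element of $p$-power order, and $O_p(G)$ is the largest normal $p$-subgroup. Put
$$e_p(G)=\text{the largest order of a $p$-element of }G/O_p(G).$$
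If $E$ is a power of $p$, then $e_p(G)\le E$ means that $g^E\in O_p(G)$ for every $p$-element $g$. In particular, $e_p(G)=1$ means that $G$ has a normal Sylow $p$-subgroup.

We use two elementary facts.

**(2.1)** We have $e_p(G/N)\le e_p(G)$ for every normal subgroup $N$, with equality if $N$ is central.

The inequality holds because $p$-elements lift to $p$-elements and $O_p(G)$ maps into $O_p(G/N)$. If $N$ is central, the preimage of $O_p(G/N)$ is normal and nilpotent, so its $p$-elements lie in $O_p(G)$.

**(2.2)** Let $C$ be a power of $p$, and let $B$ be a subgroup of index at most $C$ in a $p$-group $P$. Then $u^C\in B$ for all $u\in P$.

Indeed, the size of the $\langle u\rangle$-orbit of the coset $B$ is a power of $p$ not exceeding $C$.

## 3. Proof of Theorem C

Put $a=\lfloor n/(p-1)\rfloor$ and $b=v(\chi)+2a$. Legendre's formula and the inequality $n+a<p(a+1)$ give
$$v(n!)\le a,\qquad v((n+a)!)\le a+v(a!)\le2a.\tag{3.1}$$
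Over our field, representations of $p$-groups are semisimple, and each irreducible one is induced from a one-dimensional representation of a subgroup.

**Step 1: a polarization whose degree has small valuation.** The denominator of the $n$-th Todd polynomial has valuation $a$ [Hir, Lemma 1.7.3]. As observed in [KZ], Riemann–Roch then shows that some Chern number of $X$ has valuation at most $v(\chi)+a$.

By Galois descent for $k(X)/k(X)^G$, the generic fibre of $T_X$ has a $G$-invariant basis. This basis gives an equivariant rational section of the full flag bundle of $T_X$. Let $Y$ be the closure of its image.

The morphism $Y\to X$ is equivariant and birational. The pullback of $T_X$ to $Y$ has a filtration whose quotients are $G$-linearized line bundles. Each Chern number of $X$ is an integral combination of intersection numbers of these bundles. Hence there are linearized line bundles $L_1,\dots,L_n$ on $Y$ with
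$$v(L_1\cdots L_n)\le v(\chi)+a.$$

The identity
$$n!\,L_1\cdots L_n=\sum_{I\subset\{1,\dots,n\}}(-1)^{n-|I|}\Big(\sum_{i\in I}L_i\Big)^n$$
now gives a linearized line bundle $L$ with $v(L^n)\le b$. After adding $p^N$ times an ample linearized bundle, with $N\gg0$, we may assume that $L$ is ample. Degrees below are taken with respect to $L$.

**Step 2: cutting down to a point.**

*Claim.* Let $H\subset G$ preserve an integral closed subvariety $Z\subset Y$ of dimension $d$, with $v(\deg Z)\le b$. Then some subgroup of $H$ of index at most $p^{d(b+2a)+v(\deg Z)}$ fixes a point of $Z$.

We use induction on $d$. The case $d=0$ is clear. Suppose $d>0$. Choose $m_0\gg0$ with $m_0\equiv1\pmod p$, and put
$$m_j=m_0+j+\lfloor j/(p-1)\rfloor\qquad(0\le j\le d).$$
These integers are prime to $p$, and $m_d-m_0\le n+a$. Lagrange interpolation of the Hilbert polynomial gives
$$\frac{\deg Z}{d!}=\sum_{i=0}^d\frac{h^0(Z,L^{\otimes m_i})}{\prod_{j\ne i}(m_i-m_j)}.$$
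The $i$-th denominator divides $(m_i-m_0)!\,(m_d-m_i)!$, and hence divides $(n+a)!$. By (3.1), some $m=m_i$ satisfies $v(h^0(Z,L^{\otimes m}))\le b+2a$.

Irreducible representations of $H$ have $p$-power dimension. So $H^0(Z,L^{\otimes m})$ has an irreducible summand of dimension at most $p^{b+2a}$. This summand is induced from a character. Thus some subgroup $H'\subset H$ of index at most $p^{b+2a}$ has a nonzero eigensection $s$.

The cycle $\mathrm{div}(s)$ is $H'$-invariant, and its degree $m\deg Z$ has valuation $v(\deg Z)$. Group its components into $H'$-orbits. We find a component $Z'$, with stabilizer $H''$ of index $p^e$ in $H'$, such that
$$e+v(\deg Z')\le v(\deg Z).$$
The induction hypothesis for $(H'',Z')$ proves the claim.

**Step 3: conclusion.** Apply the claim to $(G,Y)$. We obtain a subgroup $G_1$ of index at most $p^{n(b+2a)+b}$ that fixes a point $x\in X$.

The order of $G_1$ is invertible in the field, so $G_1$ acts faithfully on $T_xX$. In a suitable basis it acts by monomial matrices. Its subgroup of diagonal matrices is generated by at most $n$ elements and has index at most $p^{v(n!)}\le p^a$. Finally,
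$$n(b+2a)+b+a\le(n+1)(v(\chi)+4a).\qquad\square$$

## 4. Packing forces normal $p$-subgroups

Say that a compact metric space has *property $(P_n)$* if the following holds for all $r,\delta>0$: a subset of a closed ball of radius $r$, whose points are at mutual distance at least $\delta$, has at most $(1+4r/\delta)^{2n}$ elements.

**Proposition 4.1.** Let a finite group $G$ act by isometries, not necessarily faithfully, on a compact metric space $(Y,d)$ with property $(P_n)$, where $n\geq 1$. Let $C$ and $E$ be powers of $p$, and put $\rho=n+\log_pC$. Assume:

- **(a)** every $p$-subgroup of $G$ has an abelian subgroup of index at most $C$ generated by at most $n$ elements;
- **(b)** $g^C$ has a fixed point for every $p$-element $g$;
- **(c)** every point stabilizer satisfies $e_p(G_y)\le E$.

Then:

1. If $C=E=1$ and $p>25^n$, then $e_p(G)=1$.
2. In general, $e_p(G)\le C\cdot\max\{CE,\ p\rho(4\rho+1)^{2n}\}$.

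*Proof.* Put $N=O_p(G)$, and give $Y/N$ the metric defined by the distance between orbits. A separated subset of a ball in $Y/N$ lifts to a separated subset of a ball of the same radius in $Y$. So $Y/N$ has property $(P_n)$. Stabilizers in $G/N$ are images of stabilizers in $G$, and (a)–(c) pass to the action of $G/N$ on $Y/N$. We may therefore assume that $O_p(G)=1$.

By (c), (a) and (2.2), we have:

$(*)$ If two $p$-elements $g,h$ have a common fixed point, then $g^{CE}$ and $h^{CE}$ commute.

If $g$ and $h$ have nonempty fixed sets, let $r(g,h)$ be the distance between these sets. It is attained, by compactness.

*Proof of (1).* Every $p$-element has a fixed point. Suppose that some pair of $p$-elements does not commute. Choose such a pair $(g,h)$ with $r=r(g,h)$ minimal. By $(*)$, $r>0$. Choose points $x=gx$ and $y=hy$ with $d(x,y)=r$.

The points $g^iy$, for $0\le i\le25^n$, all lie at distance $r$ from $x$. By $(P_n)$ with $\delta=r$, two of them are at distance less than $r$. Hence
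$$d(uy,y)<r\quad\text{for some }u=g^i,\quad 1\le i\le25^n.$$
Since $i<p$, the element $u$ generates $\langle g\rangle$. The element $uhu^{-1}$ fixes $uy$, so it commutes with $h$ by minimality of $r$.

By symmetry, there is a generator $t$ of $\langle h\rangle$ such that $tgt^{-1}$ commutes with $g$. Consider the commutator
$$[u,t]=(utu^{-1})\,t^{-1}=u\,(tu^{-1}t^{-1}).$$
The first expression shows that it commutes with $t$, and the second that it commutes with $u$.

Thus $\langle g,h\rangle=\langle u,t\rangle$ is nilpotent. It is generated by $p$-elements, so it is a $p$-group. By (a) it is abelian, a contradiction.

So all $p$-elements commute. They form a normal $p$-subgroup, which proves (1).

*Proof of (2).* Put $\kappa=(4\rho+1)^{2n}$ and $M=\max\{CE,p\rho\kappa\}$. Let $S$ be the set of $p$-elements that have a fixed point and have order greater than $M$. By (b), it suffices to show that $S$ is empty.

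For $g\in S$, let $g^*$ be the subgroup of order $p$ in $\langle g\rangle$. We show that these subgroups commute pairwise. Since $S$ is stable under conjugation, they then generate a normal $p$-subgroup, and this forces $S=\varnothing$.

Suppose otherwise. Among the pairs $g,h\in S$ with $[g^*,h^*]\neq1$, choose one with $r=r(g,h)$ minimal. We have $g^*\subset\langle g^{CE}\rangle$, and likewise for $h$. So $(*)$ gives $r>0$.

Choose $x$ and $y$ as before. Property $(P_n)$ with $\delta=r/\rho$ gives
$$d(uy,y)<r/\rho\quad\text{for some }u=g^i,\quad 1\le i\le\kappa.$$
The element $h_j=u^jhu^{-j}\in S$ fixes $u^jy$, and $d(u^jy,u^ly)<r$ for $0\le j,l\le\rho$. By minimality of $r$, the groups $h_0^*,\dots,h_\rho^*$ commute pairwise.

The groups $B_j=\langle h_0^*,\dots,h_j^*\rangle$, for $j\le\rho$, are therefore elementary abelian. By (a) they have rank at most $\rho$. Hence $B_j=B_{j-1}$ for some $1\le j\le\rho$. Since $uB_{j-1}u^{-1}\subset B_j$, the element $u$ normalizes $B_{j-1}$.

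Being a $p$-element, $u$ acts unipotently on this $\mathbb F_p$-vector space of dimension at most $\rho$. Let $q$ be the least power of $p$ with $q\ge\rho$. Then $u^q=g^{iq}$ centralizes $B_{j-1}$, which contains $h^*$.

But $0<iq<p\rho\kappa\le M$, so $g^{iq}\ne1$. Therefore $g^*\subset\langle g^{iq}\rangle$ centralizes $h^*$, a contradiction. $\square$

## 5. Invariant metrics

Let $V$ be a projective klt variety. A smooth Hermitian metric on the $\mathbb Q$-line bundle $-K_V$ determines an *adapted measure* $\Omega$ of finite mass. On $V_{\rm reg}$ this is a smooth volume form, whose Ricci form is the curvature of the Hermitian metric.

We use the following special case of [GSS, Theorem 1.1 and Corollary 1.1].

**Theorem (Guo–Song–Sturm).** Let $V$ be a projective klt variety of dimension $m\ge2$, with a smooth Kähler form $\theta$ and a smooth adapted measure $\Omega$. Let $\omega\in[\theta]$ be a closed positive current with bounded local potentials and $\omega^m=\Omega$. Suppose that on $V_{\rm reg}$ it is a smooth Kähler metric with $\mathrm{Ric}(\omega)\ge-\omega$. Then the metric measure completion of $(V_{\rm reg},\omega,\omega^m)$ is a compact $\mathrm{RCD}(-1,2m)$ space. The identity of $V_{\rm reg}$ extends to a homeomorphism from this completion to $V$.

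The only property of RCD spaces that we need is the Bishop–Gromov inequality [Stu, Theorem 2.3].

**Proposition 5.1.** Let a finite group $G$ act on a projective klt variety $V$ of dimension $m$, with $1\le m\le n$. Suppose that $-K_V$ is ample or that $K_V\sim_{\mathbb Q}0$. Then $V$ has a $G$-invariant distance which induces its complex topology and has property $(P_n)$.

*Proof.* By averaging, choose an invariant Kähler form $\theta$ in an ample class, and an invariant smooth metric on $-K_V$ with semipositive curvature. Normalize the adapted measure $\Omega$ to have mass $\int_V\theta^m$.

There is a unique closed positive current $\omega\in[\theta]$ with bounded potentials and $\omega^m=\Omega$, and it is a smooth Kähler metric on $V_{\rm reg}$. See [EGZ, §§6–7] and [BBEGZ, Appendix B]. By uniqueness, $\omega$ is $G$-invariant. On $V_{\rm reg}$ we have $\mathrm{Ric}(\omega)=\mathrm{Ric}(\Omega)\ge0$.

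Suppose $m\ge2$, and apply the theorem above to $\varepsilon\omega$ for every $\varepsilon>0$. After rescaling, we find that $\omega$ defines a distance on $V$ and a measure $\mu$ of full support which satisfy $\mathrm{RCD}(-\varepsilon,2m)$. The group $G$ acts by isometries, by continuity. Letting $\varepsilon\to0$ in the Bishop–Gromov inequality gives
$$\mu(B(y,R))\le(R/s)^{2m}\mu(B(y,s))\qquad(0<s\le R).$$
If $m=1$, then $V$ is smooth and this inequality is classical.

Now take finitely many points at mutual distance at least $\delta$ in a closed ball of radius $r$. The open balls of radius $\delta/2$ around them are disjoint. Let $y$ be the centre of one of least measure. All these balls lie in $B(y,2r+\delta/2)$. So there are at most $(1+4r/\delta)^{2m}$ of them. $\square$

## 6. Reduction of dimension

Let $\epsilon_p(m)$ be the supremum of $e_p(H)$ over all finite groups $H$ of birational transformations of rationally connected varieties of dimension at most $m$. It is a power of $p$ or $\infty$, and $\epsilon_p(0)=1$.

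We use the equivariant minimal model program in its absolute and relative forms; see [BCHM, Corollary 1.3.3] and [PS16, §2]. We also use that klt log Fano varieties are rationally connected [Zha, HM].

### Point stabilizers

**Lemma 6.1.** Let a finite group $\Gamma$ act faithfully on a smooth variety $V$ of dimension $m$. Suppose that it preserves a rationally connected closed subvariety $T\subsetneq V$. Then $e_p(\Gamma)\le\epsilon_p(m-1)$. Moreover, $\Gamma$ acts faithfully on a rationally connected variety of dimension $m$.

*Proof.* Let $\mathcal N$ be the normal bundle of $T_{\rm reg}$. Suppose an element acts trivially on its total space. At a point of $T_{\rm reg}$, its differential is then unipotent and of finite order, hence trivial. So the element is trivial. Thus $\Gamma$ acts faithfully on $\mathcal N$, which is rationally connected of dimension $m$.

Let $Z$ be the kernel of the action on $\mathbb P(\mathcal N)$. An element of $Z$ acts on each fibre of $\mathcal N$ by a root of unity, which is constant because $T_{\rm reg}$ is connected. Hence $Z$ is central.

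The group $\Gamma/Z$ acts faithfully on $\mathbb P(\mathcal N)$, which is rationally connected of dimension $m-1$. Now apply (2.1). $\square$

**Lemma 6.2.** Let a finite group $\Gamma$ act faithfully on a quasi-projective klt variety $V$ of dimension $m\ge1$, fixing a point $y$. Then both conclusions of Lemma 6.1 hold.

*Proof.* For $m=1$, take $T=\{y\}$. For $m\ge2$, we recall the standard construction of an invariant Kollár component.

Write $K_V$ as the pullback of $K_{V/\Gamma}+\Delta$. The pair $(V/\Gamma,\Delta)$ is klt [KM, Proposition 5.20]. By [XuC, Lemma 1], there is a projective birational morphism $W\to V/\Gamma$ with the following properties:

- it is an isomorphism away from the image of $y$, and its fibre over that point is supported on a prime divisor $D$;
- the pair $(W,\Delta_W+D)$ is plt, where $\Delta_W$ is the strict transform of $\Delta$;
- $-(K_W+\Delta_W+D)$ is relatively ample.

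Let $W'\to V$ be the normalization of $W$ in $\mathbb C(V)$, and let $D'$ be the reduced preimage of $D$. Then $K_{W'}+D'$ is the pullback of $K_W+\Delta_W+D$. So $(W',D')$ is plt, and $D'$ is normal.

The divisor $D'$ is the whole fibre over $y$. It is therefore connected, and hence irreducible. By adjunction it is klt log Fano, so it is rationally connected. Apply Lemma 6.1 to $W'_{\rm reg}$ and $D'\cap W'_{\rm reg}$. $\square$

### Fibrations

Say that a $\Gamma$-variety has *property (R)* if it contains an invariant rationally connected closed subvariety other than itself. We use the following result, whose proof does not involve boundedness.

**Lifting theorem** [PS16, Corollaries 3.7 and 3.8]. Let $V\to W$ be an equivariant surjective morphism of normal projective varieties, with connected fibres. Suppose that $V$ is klt and that $-K_V$ is relatively ample. If $W$ has property (R), then so does $V$. Consequently, (R) lifts along the divisorial contractions and flips of an equivariant minimal model program.

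**Lemma 6.3.** Let $V\to B$ be a $\Gamma$-equivariant surjective morphism from a smooth projective variety to a smooth projective curve, with rationally connected general fibre. If $\Gamma$ fixes a point of $B$, then $V$ has property (R).

*Proof.* We use induction on $\dim V$. If $\dim V=1$, then $V=B$ and the fixed point suffices.

Otherwise, a $\Gamma$-minimal model program over $B$ ends with a Mori fibre space $V'\to W$ over $B$. The general fibre of $W\to B$ is rationally connected, and $\dim W<\dim V$. By induction, an equivariant resolution of $W$ has property (R). Taking the image of the subvariety shows that $W$ has (R). The lifting theorem gives (R) for $V'$, and then for $V$. $\square$

**Proposition 6.4.** Let $f:V\to W$ be a $G$-equivariant surjective morphism of projective varieties, with $0<\dim W<\dim V=m$. Suppose that $G$ is finite and acts faithfully on $V$, and that $W$ and the general fibre are rationally connected. Then $e_p(G)\le\epsilon_p(m-1)$.

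*Proof.* We may assume that $V$ and $W$ are smooth and that $E=\epsilon_p(m-1)$ is finite. Let $N$ be the kernel of the action on $W$. Choose a dense open set $U\subset W$ over which $f$ is smooth, with rationally connected fibres on which $N$ acts faithfully.

Fix a $p$-element $g\in G$, and put $\Gamma=N\langle g\rangle$. We must show that $g^E\in O_p(G)$.

*Step 1: an equivariant curve.* Since $H^i(W,\mathcal O_W)=0$ for $i>0$, the holomorphic Lefschetz formula gives a point $w_0\in W$ fixed by $g$. Let $\zeta$ be a root of unity of order $|\Gamma/N|$, and put $s=\dim W$.

Choose local coordinates at $w_0$ that are eigenfunctions of $g$. They define an equivariant étale map $z:W_0\to\mathbb A^s$ on an invariant neighbourhood $W_0$ of $w_0$, with $z(w_0)=0$. Here $g$ acts on $\mathbb A^s$ by $\mathrm{diag}(\zeta^{a_1},\dots,\zeta^{a_s})$, and we take all $a_i\ge1$.

Choose $c\in\mathbb A^s$ outside the closure of $z(W_0\setminus U)$. The map
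$$\mathbb A^1\to\mathbb A^s,\qquad t\mapsto(c_1t^{a_1},\dots,c_st^{a_s})$$
is equivariant for the action $t\mapsto\zeta t$.

Let $B$ be the smooth completion of the component of $W_0\times_{\mathbb A^s}\mathbb A^1$ through $(w_0,0)$. This component is étale over $\mathbb A^1$. Hence $\Gamma/N$ acts faithfully on $B$ with a fixed point, and the equivariant morphism $B\to W$ sends the general point into $U$.

*Step 2: the family over the curve.* Let $V_B$ be an equivariant resolution of the unique component of $V\times_WB$ that dominates $B$. The group $\Gamma$ acts faithfully on $V_B$, because $\Gamma/N$ acts faithfully on $B$ and $N$ acts faithfully on the general fibre.

We have $\dim V_B\le m$. Lemmas 6.3 and 6.1 give $e_p(\Gamma)\le E$. So $g^E\in O_p(\Gamma)$, and therefore
$$[g^E,N]\subset O_p(\Gamma)\cap N\subset O_p(N).$$

*Step 3: conclusion.* Consider the normal subgroup
$$H=\{x\in G:\ [x,N]\subset O_p(N)\ \text{ and }\ xN\in O_p(G/N)\}$$
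of $G$. It contains $g^E$, by Step 2 and because $e_p(G/N)\le E$.

The group $H/O_p(N)$ is a central extension of a $p$-group, so it is nilpotent. Thus $H$ has a unique Sylow $p$-subgroup, which is normal in $G$. Hence $g^E\in O_p(G)$. $\square$

## 7. Proof of Theorem A

Put $\chi=\chi(X,\mathcal O_X)$. In case (RC) we have $\chi=1$. In case (CY) we need the following standard facts.

**Lemma 7.1.** In case (CY), $G$ acts biregularly on a projective klt variety $V$ birational to $X$ with $K_V\sim_{\mathbb Q}0$. Moreover, $|\chi|\le2^n$.

*Proof.* We may assume that $G$ acts biregularly on $X$. Write $K_X$ as the pullback of $K_{X/G}+\Delta$. The $\mathbb Q$-factorial klt pair $(X/G,\Delta)$ has numerical log Kodaira dimension zero, since $K_X$ has numerical dimension zero. Such a pair has a minimal model $(W,\Delta_W)$ with $K_W+\Delta_W\sim_{\mathbb Q}0$; see [Gon].

Let $V$ be the normalization of $W$ in $\mathbb C(X)$. The map $X/G\dashrightarrow W$ extracts no divisors, so $K_V$ is the pullback of $K_W+\Delta_W$. Thus $V$ is klt and $K_V\sim_{\mathbb Q}0$.

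By the Bochner principle [GGK, Theorem A], holomorphic forms on $V_{\rm reg}$ are parallel for a singular Ricci-flat metric. Hence
$$h^i(X,\mathcal O_X)=h^0(X,\Omega_X^i)\le\binom ni,$$
and $|\chi|\le2^n$. $\square$

### The constants

For each prime $p$, put
$$C=C_p=p^{(n+1)(v(\chi)+4\lfloor n/(p-1)\rfloor)}.$$
If $p\le25^n$, let $Q=Q_p$ be the largest power of $p$ not exceeding $2^{20n^2}$. If $p>25^n$, put $Q=1$. In the latter case $C=1$ as well, because $p>n+1$ and $p>|\chi|$.

Since $v(\chi)\le n$, we have $\rho=n+\log_pC\le n+5n(n+1)\le11n^2$. For $p\le25^n$ this gives
$$p\rho(4\rho+1)^{2n}\le25^n\cdot11^n\cdot(45n^2)^{2n}\le(32n)^{4n}\le2^{20n^2}.\tag{7.1}$$
Put $E_m=QC^{2m}$.

### The induction

**Claim.** We have $\epsilon_p(m)\le E_m$ for $0\le m\le n$. The group $G$ of Theorem A satisfies $e_p(G)\le E_n$.

The case $m=0$ is trivial. Let $1\le m\le n$, and assume $\epsilon_p(m-1)\le E_{m-1}$.

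First let a finite group $H$ act faithfully on $V$, where either $V$ is a klt Fano variety of dimension $m$, or $m=n$ and $V$ is the variety of Lemma 7.1. We check the hypotheses of Proposition 4.1 with $E=E_{m-1}$.

- Proposition 5.1 provides an invariant distance with property $(P_n)$.
- Theorem C, applied on an equivariant resolution of $V$, gives (a).
- Theorem C, applied to cyclic $p$-subgroups on that resolution, gives (b).
- Lemma 6.2 and the induction hypothesis give (c).

If $p>25^n$, Proposition 4.1(1) gives $e_p(H)=1$. If $p\le25^n$, we use Proposition 4.1(2) and (7.1). Since $e_p(H)$ is a power of $p$, they give
$$e_p(H)\le C\max\{CE_{m-1},Q\}=E_m.$$

Now let $H$ be any finite group of birational transformations of a rationally connected variety of dimension $m$. The equivariant minimal model program gives a Mori fibre space $V\to W$ with a faithful action of $H$ on $V$. If $W$ is a point, then $V$ is Fano and the previous argument applies. Otherwise, Proposition 6.4 gives $e_p(H)\le E_{m-1}$.

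This proves $\epsilon_p(m)\le E_m$. Taking $m=n$ proves the claim for $G$ in both cases.

### Conclusion

For $p>25^n$ we have $E_n=C=1$. The Sylow $p$-subgroup of $G$ is therefore normal, and it is abelian by Theorem C. This proves part (1).

For any prime $p$, let $A_p$ be the subgroup generated by the elements $g^{CE_n}$, where $g$ runs over the $p$-elements of $G$. It is characteristic in $G$.

By the claim, each $g^{E_n}$ lies in $O_p(G)$. Apply Theorem C and (2.2) to $O_p(G)$. They show that $A_p$ lies in an abelian $p$-group generated by at most $n$ elements. So $A_p$ is itself such a group.

Let $P$ be a Sylow $p$-subgroup of $G$; it contains $A_p$. By Theorem C, $P$ has an abelian subgroup $B$ of index at most $C$ generated by at most $n$ elements. The $CE_n$-th powers of elements of $B$ lie in $A_p$. Hence
$$[P:A_p]\le C(CE_n)^n=C_p^{\,2n^2+n+1}Q_p^{\,n}.$$

Put $A=\prod_pA_p$. This is a characteristic abelian subgroup generated by at most $n$ elements. It remains to bound its index.

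Let $T=\prod_pp^{\lfloor n/(p-1)\rfloor}$. Since $\lfloor n/(p-1)\rfloor\le\lfloor2n/p\rfloor$, the integer $T$ divides $(2n)!$. So $T\le2^{2n^2}$, and
$$\prod_pC_p=(|\chi|\,T^4)^{n+1}\le2^{(n+1)(n+8n^2)}\le2^{18n^3}.$$
Multiply the bounds for $[P:A_p]$ over the primes dividing $|G|$, and use $2n^2+n+1\le4n^2$. This gives
$$\log_2[G:A]\le72n^5+20n^3w.$$
Finally, $w\le25^n$ and $n\le2^{n-1}$, so
$$72n^5+20n^3w\le72\cdot32^{n-1}+500\cdot200^{n-1}\le3\cdot200^n.$$
This proves part (2). $\square$

### Proof of Corollary B

1. The first assertion is Theorem A(1). The essential dimension of $G$ is the least dimension of a faithful $G$-variety that is equivariantly dominated by a linear representation. Such a variety is unirational, hence rationally connected. The Sylow $p$-subgroups of $\mathrm{PSL}_2(\mathbb F_p)$ are not normal.
2. The subgroup $A$ has a faithful representation of dimension $n$. The induced representation of $G$ is faithful and has dimension $n[G:A]$.
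3. By Lemma 6.2, the group acts faithfully on a rationally connected variety of dimension $n$. $\square$
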